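\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\Mct}{\mathcal M^{\mathrm{ct}}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\DRL}{DRL}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\CT}{CT}

\title[A non-abelian Hain formula]{A non-abelian Hain formula: double ramification cycles for linear series of every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

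\begin{abstract}
We compute the virtual class of the locus of pointed curves of compact type that carry a linear series of rank $r$ with all of its ramification prescribed. The answer is Hain's formula for the double ramification cycle, with the integers replaced by the weight lattice of $\mathrm{SL}_{r+1}$ and with new factors given by the Weyl denominator and the discriminant. It holds in the Chow ring, in every genus and rank. The proof replaces a linear series by a flag of Wronskians and analyses residues and periods along pluricanonical double ramification loci.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $g\ge0$ and $n,r\ge1$ with $2g-2+n>0$, and put $N=r+1$. A linear series $V\subset H^0(C,L)$ of degree $d$ and rank $r$ on a smooth curve of genus $g$ has at each point a vanishing sequence $a=(a_1<\dots<a_N)$. At almost all points this is $\rho=(0,1,\dots,N-1)$, and the weights $\wt(a)=\sum_j(a_j-\rho_j)$ add up to $Nd+N(N-1)(g-1)$. For vanishing sequences $\mathbf a=(a^1,\dots,a^n)$ of exactly this total weight, consider
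\[
\ca H^r_g(\mathbf a)=\{(C,p_1,\dots,p_n): \text{some $g^r_d$ on $C$ has vanishing $a^i$ at each $p_i$}\}\subset\ca M_{g,n}.
\]
The stack $\ca G^r_g(\mathbf a)$ of such series is finite over this locus, because the Wronskian determines a series up to finitely many choices. For $r=1$ we obtain Hurwitz loci. Every Brill--Noether locus in $\ca M_g$ is a finite union of images of loci $\ca H^r_g(\mathbf a)$.

These are non-abelian versions of the double ramification locus. A function with divisor $\sum m_ip_i$ is the solution of a first order Fuchsian equation with exponents $m_i$ and trivial monodromy. A series as above is the solution space of a Fuchsian equation of order $N$ with exponents $a^i$ and trivial monodromy. The expected codimension is $g\dim\mathbb G_m$ in the first case, and $g\dim\mathrm{PGL}_N=g(N^2-1)$ in the second.

In the abelian case, Eliashberg's problem of computing the class was solved on the space $\Mct_{g,n}$ of curves of compact type by Hain \cite{Hain}, and on $\overline{\ca M}_{g,n}$ by Janda, Pandharipande, Pixton and Zvonkine \cite{JPPZ}. For the pluricanonical version, the work of Holmes and Schmitt \cite{HS} and of \cite{BHPSS} expresses the same formula through strata of differentials. We solve the non-abelian problem on $\Mct_{g,n}$.

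\begin{theorem}\label{thm:main}
Let $\DR^r_g(\mathbf a)$ be the virtual class of limit linear series with vanishing $\mathbf a$, and let $P^r_g(\mathbf a)$ be the tautological class defined by the graph sum \eqref{eq:formula}. For all $g$, $r$ and $\mathbf a$,
\[
\DR^r_g(\mathbf a)=N^g\,P^r_g(\mathbf a)\ \in\ A^{g(N^2-1)}(\Mct_{g,n}).
\]
\end{theorem}

We first define the two sides, then give some consequences and describe the proof.

\subsection{The virtual class}\label{sec:cycle}
As in \cite{EH1}, we add base points to make the line bundles non-special. Consider curves $(C,p_1,\dots,p_n,q_1,\dots,q_\nu)$ of compact type that are stable in the sense of \cite{Hassett}, with weight $1$ at the $p_i$ and a very small weight $\varepsilon$ at the $q_l$. Put $H=\sum q_l$. Let $S$ be the open substack where
\begin{equation}\label{eq:ample}
\ca O_C(H)\otimes\omega_C(\textstyle\sum p_i)^{-N}\quad\text{is ample.}
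\end{equation}
It is smooth, and it is flat over $\Mct_{g,n}$. Suitable sections $q_l$ exist \'etale locally on $\Mct_{g,n}$. Finitely many such systems, together with their Galois conjugates, extend over an alteration by properness of the Hassett spaces (compare \cite{dJ}). So for large $\nu$ some alteration $S'\to\Mct_{g,n}$ lifts to $S$. In particular, pullback to $S$ is injective on rational Chow rings.

Take $\nu$ large. Over the smooth curves in $S$, the series $g^r_{d+\nu}$ with vanishing at least $a^i$ at $p_i$ form a Cohen--Macaulay stack $G$ of the expected dimension. The series we want are those that vanish along $H$. For $x\in\{p_2,\dots,p_n,q_1,\dots,q_\nu\}$, view $V_x=V\otimes L^{-1}|_x$ inside the space of jets of high order at $x$. These jet spaces form vector bundles on the universal Jacobian, which is proper over $S$. Let $\mathbf{Gr}$ be the fibre product of their Grassmann bundles, and let $\overline G\subset\mathbf{Gr}$ be the closure of $G$. Vanishing along $H$ is imposed by the Euler class
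\[
\mathsf b=\prod_{l=1}^\nu e\big(V_{q_l}^\vee\otimes q_l^*\ca O(-q_1-\dots-q_{l-1})\big).
\]

\begin{definition}
$\DR^r_g(\mathbf a)$ is the class on $\Mct_{g,n}$ whose pullback to $S$ is the pushforward of $\mathsf b\cap[\overline G]$.
\end{definition}

That such a class exists, and does not depend on $\nu$, is part of Theorem~\ref{thm:main}.

\subsection{The graph sum}
Let $\Lambda=\mathbb Z^N/\mathbb Z(1,\dots,1)$. For $w\in\Lambda$ and $g'\ge0$ put
\begin{gather*}
|w|^2=\sum_jw_j^2-\frac1N\Big(\sum_jw_j\Big)^2,\qquad \Delta(w)=\prod_{j<k}(w_k-w_j),\\
R_{w,g'}(z)=e^{|w|^2z/2}\,\big(1+t\,\Delta(w)^2z^{N(N-1)}\big)^{g'}.
\end{gather*}
A \emph{weighting} of a stable tree $\Gamma$ is a function $w$ from its half-edges to $\Lambda$ such that
\begin{enumerate}
\item $w(h)+w(h')=0$ for every edge $\{h,h'\}$;
\item the first leg has weight $(a^1_N,\dots,a^1_1)$;
\item for $i\ge2$, the $i$th leg has weight $\sigma_ia^i$ for a permutation $\sigma_i\in\mathfrak S_N$.
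\end{enumerate}
Let $w(v)$ be the sum of the weights at a vertex $v$, and let $\chi_v=2-2g(v)-n(v)$. The multiplicity of $w$ is
\[
\operatorname{mult}(w)=\prod_{i\ge2}\sgn(\sigma_i)\prod_v\CT\big[y^{w(v)}\Delta(y)^{\chi_v}\big].
\]
Here $y_1\cdots y_N=1$, we expand in the $y_j/y_k$ with $j<k$, and $\CT$ is the constant term. Only finitely many weightings have non-zero multiplicity.

An edge $e$ cuts $\Gamma$ into an \emph{inner} part, containing the first leg, and an \emph{outer} part, of genus $g_e$. Let $\psi_e$ and $\psi'_e$ be the cotangent classes at its outer and inner half-edges, and let $w_e$ be the weight of the outer one. We define $P^r_g(\mathbf a)$ to be the coefficient of $t^g$ in the codimension $g(N^2-1)$ part of
\begin{multline}\label{eq:formula}
\sum_{\Gamma,w}\frac{\operatorname{mult}(w)}{|\operatorname{Aut}\Gamma|}\,\xi_{\Gamma*}\Bigg[\prod_ve^{-|\rho|^2\kappa_1(v)/2}\cdot R_{a^1,g}(\psi_1)\prod_{i=2}^nR_{a^i,0}(\psi_i)\\
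\cdot\prod_e\frac{1-R_{w_e,g_e}(\psi_e)/R_{w_e,g_e}(-\psi'_e)}{\psi_e+\psi'_e}\Bigg].
\end{multline}
For the group $\mathbb G_m$ the lattice is $\mathbb Z$, the Weyl group is trivial, and there are no roots. With the factors in $t$ omitted, the codimension $g$ part of the same sum is then Hain's formula.

\subsection{Consequences}
Let $\widetilde{\ca H}^r_g(\mathbf a)\subset\Mct_{g,n}$ be the locus of curves having a limit $g^r_d$ with vanishing at least $a^i$ at $p_i$. Call a component of it \emph{regular} if it has codimension $g(N^2-1)$ and meets $\ca M_{g,n}$.

\begin{corollary}\label{cor:closure}
The class $N^gP^r_g(\mathbf a)$ is represented by a cycle supported on $\widetilde{\ca H}^r_g(\mathbf a)$, in which each regular component has the multiplicity given by $\ca G^r_g(\mathbf a)$. If all components are regular, it is the class of the closure of $\ca H^r_g(\mathbf a)$ with these multiplicities. This is always the case for $r=1$.
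\end{corollary}

Taking every $a^i$ of weight one and forgetting the markings gives explicit cycles of the expected codimension on the classical Brill--Noether loci in $\Mct_g$.

\begin{corollary}\label{cor:poly}
For fixed $g$, $n$ and $r$, the class $\DR^r_g(\mathbf a)$ is piecewise polynomial in $\mathbf a$, of degree at most $(4g-2+n)\binom N2+(2g-1)r$.
\end{corollary}

\begin{example}
The following checks are not used in the proof. Let $g=r=1$, $n=4$ and $a^i=(0,e_i)$. On a fibre over $\ca M_{1,1}$ the formula has degree
\[
2\sum x_2x_3x_4(x_2+x_3+x_4),
\]
summed over $x_i\in\{1-e_i,3-e_i,\dots,e_i-1\}$ with $x_2+x_3+x_4<-e_1$. This agrees with Lian's count of pencils on an elliptic curve \cite{Lian}, which is piecewise polynomial of degree $7$. For $g=1$, $r=2$ and nine sequences $(0,1,3)$ the degree is $8!$, the number of ways to order the remaining flexes of a plane cubic.
\end{example}

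\subsection{Sketch of the proof}
A complete flag in $V$ gives divisors $D_1,\dots,D_N$, the zeros of its Wronskians. These satisfy $r$ pluricanonical double ramification conditions. Conversely, divisors satisfying those conditions come from a flag exactly when certain vector-valued differentials have no residues and no periods. We show that on curves of compact type the residues and periods are sections of vector bundles, and that after adding base points they cut out no extra components. This expresses $\DR^r_g(\mathbf a)$ through abelian double ramification cycles. The periods contribute the discriminant in \eqref{eq:formula}.

The residue bundle depends on the nodes, and removing this dependence is the central step. Its Euler class differs from that of a class $\ca B$ supported on the divisors by a sum over star graphs. On each outlying vertex the flag can move in a Schubert cell, and the accompanying insertion has degree smaller than the dimension of that cell. So all the corrections push forward to zero.

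Finally we integrate out the divisors. The Euler class of $\ca B$, multiplied by the ramification conditions, is a signed sum of diagonals indexed by permutations. Integrating over the free points produces the powers of the Weyl denominator $\Delta(y)$.

\subsection{Relation to previous work and outlook}
\subsubsection*{Brill--Noether classes}
Harris and Mumford \cite{HM} and Eisenbud and Harris \cite{EH2} computed the Brill--Noether divisors, and Tarasca \cite{Tarasca} treated pencils in codimension two. Khosla \cite{Khosla} computed pushforwards of divisor classes from spaces of limit linear series. The pullbacks of Brill--Noether classes along Abel--Jacobi sections, studied in \cite{PRvZ,Molcho}, are different cycles: there the line bundle is prescribed and the ramification is free.

\subsubsection*{Hurwitz loci}
For $r=1$ the classes are tautological on all of $\overline{\ca M}_{g,n}$ by \cite{FaP}. Benirschke \cite{Ben} gave an algorithm for them by cutting out exact differentials in a stratum. Our first step extends that idea to higher rank. The star graph expansion is modelled on the formula of \cite{FP,HS}.

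\subsubsection*{Representation theory}
In genus zero, describing a flag by its Wronskians is the Bethe ansatz correspondence of Mukhin and Varchenko \cite{MV} and Frenkel \cite{Frenkel}. There Theorem~\ref{thm:main} reduces to the known equality between Schubert numbers and tensor product multiplicities. At $t=0$ the sum \eqref{eq:formula} resembles the Chern character of the Verlinde bundle \cite{MOPPZ}.

\subsubsection*{What is not proved}
We do not treat curves with non-separating nodes, and we leave a non-abelian version of Pixton's formula open. For $r\ge2$ the locus $\widetilde{\ca H}^r_g(\mathbf a)$ can have excess components, and then our class is only virtual.

\subsection{Outline of the paper}
Section~\ref{sec:spaces} introduces the spaces of divisors and the classes on them. Sections~\ref{sec:flags}, \ref{sec:star} and \ref{sec:end} carry out the three steps above. A self-contained calculation with diagonals is placed in Appendix~\ref{sec:diag}.

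\subsection{Notation and conventions}
We work over $\mathbb C$, with rational Chow groups. For a $K$-class $\ca E$ we put $c_z(\ca E)=\sum_iz^{\operatorname{rk}\ca E-i}c_i(\ca E)$, and $e(\ca E)$ is the constant term of this Laurent polynomial.

For a boundary divisor $\iota\colon\delta\to X$ in a moduli space of curves of compact type, $g_\delta$ is the genus of the outer part. We write $\psi,\psi'$ for the outer and inner cotangent classes. For a power series $f$ we put
\[
[f]_\delta=\iota_*\frac{f(-\psi')-f(\psi)}{\psi+\psi'}.
\]
If $\delta$ is smooth, the self-intersection formula gives
\begin{equation}\label{eq:exp}
\exp[f]_\delta=1+\iota_*\frac{1-e^{f(\psi)-f(-\psi')}}{\psi+\psi'}.
\end{equation}
In general $\exp\sum_\delta[f_\delta]_\delta$ is the sum over trees with these fractions as edge factors.

\section{Spaces of Wronskian divisors}\label{sec:spaces}

Until Section~\ref{sec:end} we allow arbitrary $g,n,\nu$, arbitrary vanishing sequences $a^2,\dots,a^n$, and arbitrary integers $m_1,\dots,m_N\ge0$. This generality is needed for the outlying vertices of star graphs.

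\subsection{The space and its charts}
Add $m=\sum m_k$ \emph{light} points of weight $\varepsilon'\ll\varepsilon$, and lower the weights of $p_2,\dots,p_n$ to $1-m\varepsilon'$. Let $\phi\colon X\to S$ be the part of the resulting Hassett space lying over $S$. Then $X$ is smooth and $\phi$ is proper. Light points may meet each other, the $q_l$, and $p_2,\dots,p_n$.

We call $p_1$ and the branches of the nodes \emph{special}. When a light point approaches a special point, a rational \emph{bridge} is inserted. By \eqref{eq:ample}, every component other than a bridge meets $H$. In particular the outer part of any node contains some $q_l$, so the boundary of $X$ has simple normal crossings.

Let $\pi\colon C\to X$ be the universal curve. Divide the light points into divisors $D_1,\dots,D_N$ of degrees $m_1,\dots,m_N$, and put $D_0=0$. Define
\[
\omega=\omega_\pi(p_1),\qquad L=\ca O(D_1),\qquad \ca M_j=\omega^{1-j}(D_j-D_{j-1}),\qquad\ca L_j=L\otimes\ca M_j^{-1}.
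\]

Over a small analytic neighbourhood of a point of $X$, cover the curve by the following \emph{pieces}:
\begin{itemize}
\item a thick part for each vertex $v$ of the dual graph;
\item a neck $xy=\tau_e$ for each edge $e$, with $x$ the coordinate on the outer branch;
\item a disc with coordinate $x$ around $p_1$.
\end{itemize}
The necks and the disc contain no marked points other than $p_1$. We write $v_0$ for the vertex carrying $p_1$.

\subsection{Twists and double ramification loci}
Let $b_j(p_1)$ be the degree of $\ca L_j$. For a boundary divisor $\delta$, let $b_j(\delta)$ be its degree on the outer part $C_\delta\subset C$. We assign the vector $b(\delta)\in\mathbb Z^N$ to the outer branch of the node and $-b(\delta)$ to the inner branch. With $\mathbb L_1$ the cotangent line at $p_1$, put
\[
\ca T_j=\pi^*\mathbb L_1^{b_j(p_1)}\otimes\ca O\Big(b_j(p_1)p_1-\sum_\delta b_j(\delta)C_\delta\Big).
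\]
Then $\ca L_j\otimes\ca T_j^{-1}$ has multidegree zero and is trivialised along $p_1$. It defines a section of the universal Jacobian. Let $\DRL_j\subset X$ be the preimage of the zero section, and let $\mathsf d_j\in A^g(X)$ be the pullback of its class. Over $\DRL_j$ we have $\ca L_j\cong\ca T_j$.

The bundle $\ca T_j$ has a natural connection with values in $\omega$. On a neck or on the disc it has a generator $u$ with $\nabla u=-b_ju\,dx/x$. On the thick part of $v$ it is pulled back from a line bundle $\ca T_{j,v}$ on the base. The first Chern classes of the $\ca T_{j,v}$ are the coordinates of
\[
\eta_v=b(p_1)\psi_1-\sum_{\delta\text{ between }v_0\text{ and }v}b(\delta)\,\delta.
\]
For the vertex just outside $\delta$ these are restrictions of a global class $\eta_\delta$. It is obtained by summing over $\delta$ and all divisors whose node can lie between $p_1$ and that of $\delta$.

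Since $\ca L_j$ is trivial along each node, $\eta_{j,\delta}=b_j(\delta)\psi$ on $\delta\cap\DRL_j$. Hence, for a power series $f$ in $N$ variables,
\begin{equation}\label{eq:eta}
f(\eta_\delta)-f\big(\eta_\delta+b(\delta)\delta\big)=\big[f(b(\delta)z)\big]_\delta
\end{equation}
on classes supported on the intersection of the $\DRL_j$ for those $j$ on which $f$ depends.

\subsection{The period bundles}
Let $\mathbb H$ be the first relative de Rham cohomology of $C$. In a chart it splits horizontally as $\bigoplus_v\mathbb H_v$, with $\mathbb H_v$ of rank $2g(v)$. For $j<k$ put
\[
\ca P_{jk}=\bigoplus_v\mathbb H_v\otimes\ca T_{j,v}\otimes\ca T_{k,v}^{-1},\qquad \mathsf p_k=\prod_{j<k}e(\ca P_{jk}).
\]
These local bundles glue, because $\ca T_{j,v}=\ca T_{j,v'}$ wherever the edge from $v$ to $v'$ is smoothed.

\begin{lemma}\label{lem:period}
The bundles $\ca P_{jk}$ are algebraic. On classes supported on $\bigcap_j\DRL_j$, the product $\mathsf p_2\cdots\mathsf p_N$ is the coefficient of $t^g$ in $\exp\mathsf Q$, where
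\[
\mathsf Q=g\log\big(1+t\Delta(b(p_1)\psi_1)^2\big)+\sum_\delta g_\delta\big[\log\big(1+t\Delta(b(\delta)z)^2\big)\big]_\delta.
\]
\end{lemma}

\begin{proof}
We obtain $\ca P_{jk}$ from $\mathbb H\otimes\ca T_{j,v_0}\otimes\ca T_{k,v_0}^{-1}$ by treating the divisors $\delta$ in turn, from $v_0$ outwards. Each time we twist the summand belonging to the outer part by a multiple of $\delta$. As $X$ is smooth, the result is determined at the generic points of these divisors. There it depends only on the horizontal extension of the splitting of $\mathbb H|_\delta$ to a finite order. This extension is algebraic, because the Gauss--Manin connection is.

De Rham bundles of curves have trivial Chern character in positive degree \cite{Mumford}. So the construction gives $\operatorname{ch}\ca P_{jk}=2\sum_vg(v)e^{\eta_{j,v}-\eta_{k,v}}$, where
\[
\sum_vg(v)f(\eta_v):=g\,f(\eta_{v_0})+\sum_\delta g_\delta\Big(f(\eta_\delta)-f\big(\eta_\delta+b(\delta)\delta\big)\Big).
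\]
These classes are polynomials in $\psi_1$ and the $\delta$. Two such polynomials agree in $A^*(X)$ if, for each dual tree, they agree after setting all other $\delta$ to zero. After that substitution the sum over $v$ has its literal meaning. Therefore $\mathsf p_2\cdots\mathsf p_N$ is the coefficient of $t^g$ in $\exp\sum_vg(v)\log(1+t\Delta(\eta_v)^2)$. Now apply \eqref{eq:eta}.
\end{proof}

\subsection{Ramification and residue classes}\label{sec:classes}
With $y_{ij}=c_1(p_i^*\ca M_j)$, put
\[
\mathsf b_j=e\big(\pi_*(\ca M_j|_H)\big),\qquad
\mathsf s=\prod_{i=2}^n\frac{\det\big(\prod_{c=0}^{a^i_l-1}(y_{ij}+c\psi_i)\big)_{j,l}}{\Delta(y_{i1},\dots,y_{iN})}.
\]
If $y_{i1},\dots,y_{iN}$ are the Chern roots of $V_{p_i}^\vee$, the $i$th factor of $\mathsf s$ is the Kempf--Laksov class \cite{KL} for vanishing at least $a^i$ at $p_i$. We abbreviate
\[
\Pi_k=\mathsf b_1\prod_{j=2}^k\mathsf b_j\,\mathsf d_j\,\mathsf p_j.
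\]
For $1\le k<N$ define a $K$-class of rank $m_k$ by
\begin{equation}\label{eq:B}
\ca B_k=R\pi_*\Big(\ca M_{k+1}\otimes\Big(\omega^k(D_k)-\ca O+(\ca O-\omega)\otimes\sum_{j\le k}\ca M_j^{-1}\Big)\Big).
\end{equation}
For $b\in\mathbb Z^N$ let $n_{k,b}(z,y)=\prod(z+(b_j-b_{k+1})y)$, the product over $j\le k$ with $b_j<b_{k+1}$. We define a formal class $\ca R_k$ through its Chern polynomial,
\begin{equation}\label{eq:R}
c_z(\ca R_k)=\frac{c_z(\ca B_k)}{n_{k,b(p_1)}(z,\psi_1)}\,\exp\Big(-\sum_\delta\big[\log n_{k,b(\delta)}(z,\cdot)\big]_\delta\Big).
\end{equation}
Finally, $\ell_k(b)$ is the number of pairs $i<j\le k$ with $b_i<b_j$.

\section{The class of the locus of flags}\label{sec:flags}

\begin{definition}
A point of $X$ lies in $\ca F_k$ if on every component of its curve there is a flag $\langle1\rangle=V_1\subset\dots\subset V_k$ of spaces of meromorphic sections of $L$, with $\dim V_j=j$, such that:
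\begin{enumerate}
\item away from the special points, the sections are regular and the Wronskian of $V_j$ has divisor $D_j$;
\item at each special point $h$, the orders of the sections in $V_j$ are $b_1(h),\dots,b_j(h)$.
\end{enumerate}
\end{definition}

The flag is unique, since $V_j$ is determined by $V_{j-1}$ and its Wronskian. Let $\ca F_k^H\subset\ca F_k$ be the locus where $V_k$ vanishes along $H$. Over the smooth curves, the same conditions in families define a substack $\ca F_k^\circ\subset X$. Let $Z_k$ be the sum, with their multiplicities, of the closures of those components of $\ca F^\circ_k$ whose closures meet $\ca F_k^H$.

\begin{proposition}\label{prop:flags}
\leavevmode
\begin{enumerate}
\item For $k\le N$ we have $\mathsf b_1\cdots\mathsf b_k\cap Z_k=\Pi_k\prod_{j<k}e(\ca R_j)$ in $A^*(X)$.
\item For $k<N$, the product of this class with $\mathsf d_{k+1}\,c_z(\ca R_k)$ is a polynomial in $z$.
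\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sec:proofflags}, after three lemmas.

\subsection{Adding one section}\label{sec:step}

\begin{lemma}\label{lem:family}
The set $\ca F_k$ is closed and lies in $\DRL_j$ for all $j\le k$. Give it the reduced structure. On the curve over it there are
\begin{itemize}
\item a vector bundle $E=E_k$ with a connection $E\to E\otimes\omega$,
\item a horizontal flag with $E_j/E_{j-1}\cong\ca T_j$, and
\item a map $E\to L$ taking the horizontal sections of $E_j$ onto $V_j$.
\end{itemize}
In a chart, $E$ has on each piece a frame $u_1,\dots,u_k$ adapted to the flag. This frame is horizontal on a thick part, and satisfies $\nabla u_j=-b_ju_j\,dx/x$ on a neck or on the disc.
\end{lemma}

\begin{proof}
We have $\ca F_1=X$ and $E_1=\ca O$. Assume the lemma for $k$.

\textbf{Step 1: the differential equation.}
Let $J$ be the bundle of $(k-1)$-jets of $L$ with respect to the derivation $\ca O\to\omega$. Its graded pieces are $L,L\omega,\dots,L\omega^{k-1}$. Taking jets of horizontal sections gives a map $E\to J$ whose determinant is the Wronskian. At a special point this determinant is a unit times the Vandermonde determinant of the distinct integers $b_1,\dots,b_k$. So $E\to J$ is an isomorphism away from $D_k$.

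Let $J'\subset J\otimes\omega(D_k)$ be generated by $J\otimes\omega$ and $L\omega^k(D_k)$. Locally $V_k$ is the solution space of an equation $s^{(k)}+\sum_{i<k}\alpha_is^{(i)}=0$, in which the poles of the $\alpha_i$ are bounded by $D_k$. In jet coordinates,
\begin{equation}\label{eq:system}
\nabla(y_0,\dots,y_{k-1})=\big(y_0'-y_1,\ \dots,\ y_{k-2}'-y_{k-1},\ y_{k-1}'+\textstyle\sum\alpha_iy_i\big).
\end{equation}
Thus $\nabla J\subset J'$. Write $F,\hat J,\hat J'$ for the tensor products of $E,J,J'$ with $\ca T_{k+1}^{-1}$. Over $\ca F_k\cap\DRL_{k+1}$, the inclusion $\ca L_{k+1}=L\omega^k(D_k-D_{k+1})\subset J'$ is a section $\theta$ of $\hat J'$.

By \eqref{eq:system}, on a thick part the solutions $f\in\hat J$ of $\nabla f=\theta$ are exactly the jets of the sections $s$ with $W(V_k,s)/W(V_k)=\theta$. Here $W$ denotes the Wronskian.

\textbf{Step 2: the obstructions to solving it.}
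These are of three kinds.

(a) \emph{Along $D_k$.} The map $\nabla\colon\pi_*(\hat J/F)\to\pi_*(\hat J'/F\omega)$ goes between bundles of ranks $m_k$ and $2m_k$. It is injective on fibres, since a meromorphic function with regular derivative is regular. Its cokernel $\ca B$ is a bundle of rank $m_k$. The class of $\theta$ in $\ca B$ vanishes exactly when $\theta$ has a primitive in $\hat J$ near $D_k$.

(b) \emph{On the necks and the disc.} On a neck $F$ has a frame with $\nabla f_j=\gamma_jf_j\,dx/x$, where $\gamma_j=b_{k+1}-b_j$. Expanding in powers of $x$ and $y$ shows that the cokernel $F_e$ of $\nabla\colon F\to F\omega$ is free over the base. A basis is given by
\[
y^{\gamma_j}f_j\,\frac{dx}x\quad(\gamma_j\ge0),\qquad x^{-\gamma_j}f_j\,\frac{dx}x\quad(\gamma_j<0).
\]
Let $F_v$ be the bundle of horizontal sections of $F$ on the thick part of $v$. It has basis $x^{-\gamma_j}f_j$ at the outer end of $e$, and $y^{\gamma_j}f_j$ at the inner end. Taking residues maps $F_e$ to both. Up to sign these maps are diagonal, with entries
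\begin{equation}\label{eq:entries}
\tau_e^{\max(\gamma_j,0)}\ \text{ at the outer end},\qquad \tau_e^{\max(-\gamma_j,0)}\ \text{ at the inner end}.
\end{equation}
On the disc, the cokernel $F_{p_1}$ maps isomorphically onto the subbundle of $F_{v_0}$ spanned by the basis vectors with $\gamma_j\le0$.

(c) \emph{On the thick parts.} Write $\res\theta$ for the class of $\theta$ in $\ca B\oplus F_{p_1}\oplus\bigoplus_eF_e$. Where it vanishes, $\theta$ has no periods around its poles or around the boundary circles. It then has a class in $\bigoplus_v\mathbb H_v\otimes F_v$. This bundle is filtered with graded pieces $\ca P_{j,k+1}$, $j\le k$.

\textbf{Step 3: the obstructions cut out $\ca F_{k+1}$.}
Take a point of $\ca F_{k+1}$ and, on each component, a section $s\in V_{k+1}\setminus V_k$. Then $W(V_k,s)/W(V_k)$ is a meromorphic section of $\ca L_{k+1}$ with divisor $\sum_hb_{k+1}(h)h$. So the point lies in $\DRL_{k+1}$, and $\theta$ has a primitive on each component. By \eqref{eq:entries}, $F_e$ injects on fibres into the sum of the two adjacent $F_v$. Hence all the obstructions vanish.

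Conversely, over the locus where they vanish, $\theta$ has a primitive $f$ on every piece. Away from $D_k$ put $E_{k+1}=E\oplus\ca T_{k+1}$, with $\nabla(c,u)=(\nabla c-\theta u,\nabla u)$, and map it to $L$ through $E$. If $u$ is the standard generator of $\ca T_{k+1}$ on a piece, then $u_{k+1}=(fu,u)$ completes the frame. We use this frame to extend $E_{k+1}$ across $D_k$.

By Step 1, the determinant of $E_{k+1}\to J^kL$ vanishes exactly on $D_{k+1}$. At a special point this forces $b_1,\dots,b_{k+1}$ to be distinct and $u_{k+1}$ to generate $L$. So the locus is $\ca F_{k+1}$.

These constructions are holomorphic, and they are algebraic over each boundary stratum. A closed analytic set that is constructible is Zariski closed. A holomorphic map from a reduced variety that is algebraic on each stratum is algebraic. So $\ca F_{k+1}$ is closed, and $E_{k+1}\subset J^kL$ and its flag are algebraic.
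\end{proof}

The same remark shows that the obstructions are algebraic sections of the bundles below. The map $E\to L|_H$ is a section of a bundle with Euler class $\mathsf b_1\cdots\mathsf b_k$, and its zero set is $\ca F_k^H$.

\subsection{The residue bundle}
Let $Y$ be the support of $Z_k$. In a chart, summing the residues on each thick part gives a map
\begin{equation}\label{eq:res}
\ca B\oplus F_{p_1}\oplus\bigoplus_eF_e\longrightarrow\bigoplus_vF_v
\end{equation}
of bundles on $Y$. Over $\DRL_{k+1}$, the residue theorem says that $\res\theta$ maps to zero.

\begin{lemma}\label{lem:res}
The map \eqref{eq:res} is surjective on an open set $U\subset Y$ containing $Y\cap\ca F_k^H\cap\DRL_{k+1}$. Its kernels glue to an algebraic vector bundle $\ca R$ on $U$. On classes supported on $U\cap\DRL_{k+1}$ we have $c_z(\ca R)=c_z(\ca R_k)$.
\end{lemma}

\begin{proof}
Fix a point of $Y\cap\ca F_k^H\cap\DRL_{k+1}$, and let $(\lambda_v\in F_v^\vee)_v$ annihilate the image. Then $\lambda_v$, applied to any local section of the $\ca O$-module $\hat J'$, has no residue along $D_k$. Hence it takes regular values on $\hat J'$.

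Suppose that $\lambda_v\ne0$ and that $v$ carries a point $q$ of $H$. By Cramer's rule, $\lambda_v$ acts on $L\omega^k(D_k)\subset J'$ as a non-zero multiple of $W(\ker\lambda_v)/W(V_k)$. This has order $k-1-a$ at $q$, where $a\ge1$ is one of the vanishing orders of $V_k$. But $D_k$ has multiplicity at least $k$ at $q$, so $\lambda_v$ has a pole on $\hat J'$. This is a contradiction, so $\lambda_v=0$ except on bridges.

By \eqref{eq:entries}, annihilating the $F_e$ and $F_{p_1}$ means that the $\lambda_v$ extend over the nodes to a section $\lambda$ of $F^\vee$ vanishing at $p_1$. Then $\lambda(\theta)$ is a section of the dualising sheaf supported on rational components. On a curve of compact type it must vanish. Cramer's rule gives $\lambda_v(\theta)\neq0$ whenever $\lambda_v\ne0$. So $\lambda=0$, which proves surjectivity.

Smooth curves are dense in $Y$, so the maps $F_e\to F_v$ are injective as maps of sheaves. The kernel therefore projects isomorphically onto a subsheaf of $\ca B$. These subsheaves glue, because both maps \eqref{eq:entries} are isomorphisms where $\tau_e\ne0$. They are algebraic: \'etale locally, $F_v$ is the pullback of $F$ along a section through the component $v$, and $F_e$ is the intersection of the two adjacent lattices $F_v$.

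The quotient $\ca B/\ca R$ is the cokernel of $F_{p_1}\oplus\bigoplus F_e\to\bigoplus F_v$. Filter it by taking the boundary divisors in turn from $v_0$ outwards, and then by the flag. The graded pieces are
\[
\ca T_{j,v_0}\otimes\ca T_{k+1,v_0}^{-1}\quad(\gamma_j(p_1)>0),\qquad
\big(\ca T_{j,v}\otimes\ca T_{k+1,v}^{-1}\big)\big|_{\gamma_j(\delta)\delta}\quad(\gamma_j(\delta)>0),
\]
where $v$ is the vertex just outside $\delta$. By \eqref{eq:eta} they account for the two correction factors in \eqref{eq:R}.

Finally, $[J']-[J]=[L\omega^k(D_k)]-[L]$ and $[E]=\sum_{j\le k}[\ca L_j]$. Over $\DRL_{k+1}$ we have $L\otimes\ca T_{k+1}^{-1}\cong\ca M_{k+1}$. So there $[\ca B]=\ca B_k$.
\end{proof}

\subsection{A dimension count}
Put $\cd_k=m_1+\dots+m_{k-1}+g(k^2-1)-\ell_k(b(p_1))$. Then $\cd_{k+1}-\cd_k=g+\operatorname{rk}\ca R_k+2gk$ is the number of equations used in Section~\ref{sec:step}.

\begin{lemma}\label{lem:dim}
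Near $\ca F_k^H$, the set $\ca F_k$ has codimension at least $\cd_k$ in every stratum of $X$. For $k=N$, requiring vanishing at least $a^i$ at $p_i$ for all $i\ge2$ raises this bound by $\sum_{i\ge2}\wt(a^i)$.
\end{lemma}

\begin{proof}
At a point of $\ca F^H_k$, the bundle $E$ embeds with finite cokernel in $J^{k-1}(L(-H))$. So $E^\vee\otimes L$ contains, with finite cokernel, an extension of the line bundles $\omega^{-j}(H)$ for $0\le j<k$. By \eqref{eq:ample}, their Serre duals have degree at most zero on bridges and negative degree on all other components. So these duals have no sections, and $H^1(E^\vee\otimes L)=0$. This vanishing persists at nearby points, and it implies the same vanishing on each component.

Fix such a component, of genus $g_v$, with $n_v$ special points, on which $D_k$ has degree $m_{k,v}$. Identify $V_k$ with $\mathbb C^k$ and its flag with the standard one. The flag of sections is determined by the following data:
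\begin{itemize}
\item at each special point $h$, the filtration by order, which moves in a Schubert cell of dimension $\ell_k(b(h))$; these filtrations determine $E$;
\item the line bundle $L$, with $g_v$ parameters;
\item a section of $E^\vee\otimes L$.
\end{itemize}
The graded pieces of $E^\vee\otimes L$ are the $\ca M_j$. So the last choice has
\[
m_{k,v}-\tbinom k2(2g_v-2+n_v)+k(1-g_v)
\]
parameters. The Borel subgroup, of dimension $\binom k2+k$, acts freely on the data. The flags on this component therefore move in dimension at most
\[
m_{k,v}-g_v(k^2-1)+\tbinom k2-\sum_h\Big(\tbinom k2-\ell_k(b(h))\Big).
\]
Sum over the components, using $\ell_k(b)+\ell_k(-b)=\binom k2$ at each node and the fact that the dual graph is a tree. The total is $m_k-g(k^2-1)+\ell_k(b(p_1))$. Since $D_1,\dots,D_k$ move in dimension $m_1+\dots+m_k$, this is the first claim.

For the second claim, choose also at each $p_i$ a flag in $V_N$ with a basis $s_j$ vanishing to order at least $a^i_j$. Enlarge $E$ by dividing $s_j$ by the $a^i_j$th power of a local coordinate. The enlarged bundle embeds in the jets of $L(-H)$ with respect to $\omega_C(\sum p_i)$, so \eqref{eq:ample} again gives $H^1=0$. The space of choices is proper, so this holds for all choices at nearby points. Each $p_i$ adds $\binom N2$ parameters and lowers the Euler characteristic by $\sum_ja^i_j$. The net loss is $\wt(a^i)$.
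\end{proof}

\subsection{Proof of Proposition~\ref{prop:flags}}\label{sec:proofflags}
Part (1) is clear for $k=1$. Assume it for $k$. The class $\mathsf d_{k+1}\mathsf b_1\cdots\mathsf b_k\cap Z_k$ is supported on $Y\cap\ca F_k^H\cap\DRL_{k+1}$. This set is closed in $X$ and contained in $U$. There $c_z(\ca R_k)$ is the Chern polynomial of a vector bundle, by Lemma~\ref{lem:res}. This proves (2).

On $U$, intersect $Z_k$ successively with the zero section of the Jacobian, with the section $\res\theta$ of $\ca R$, and with the period sections of $\ca P_{k,k+1},\dots,\ca P_{1,k+1}$. By Step 3 above, the result is a class $\zeta$ on $\ca F_{k+1}\cap U$. Refined Gysin maps commute. So the right side of (1) for $k+1$ is the image of the class $\mathsf b_1\cdots\mathsf b_{k+1}\cap\zeta$, localised on $\ca F_{k+1}^H$. It remains to see that $\zeta=Z_{k+1}$ near $\ca F_{k+1}^H$.

By Lemma~\ref{lem:dim}, near that locus $\ca F_{k+1}$ has codimension at least $\cd_{k+1}$ in $X$, and its boundary has larger codimension. So $\zeta$ is a cycle whose multiplicities can be computed over the smooth curves. There the arguments of Section~\ref{sec:step} apply over any base, reduced or not. Thus the $\cd_{k+1}$ equations imposed so far cut out the stack $\ca F^\circ_{k+1}$ in the smooth stack $X$. They form a regular sequence, so $\zeta$ is the fundamental cycle \cite[Proposition 7.1]{Fulton}. \qed

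\section{A sum over star graphs}\label{sec:star}

\begin{proposition}\label{prop:star}
If the entries of $b(p_1)$ are decreasing, then
\[
\phi_*\Big(\mathsf s\,\Pi_N\prod_{k<N}e(\ca R_k)\Big)=\phi_*\Big(\mathsf s\,\Pi_N\prod_{k<N}e(\ca B_k)\Big).
\]
\end{proposition}

We deduce this from a vanishing statement in which $b(p_1)$ is arbitrary.

\begin{lemma}\label{lem:vanish}
For $0\le i<\ell_N(b(p_1))$ we have $\phi_*\big(\psi_1^i\,\mathsf s\,\Pi_N\prod_{k<N}e(\ca R_k)\big)=0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:star} assuming Lemma~\ref{lem:vanish}]
Take variables $z_1,\dots,z_{N-1}$ and put $n_b(y)=\prod_kn_{k,b}(z_k,y)$. This polynomial is homogeneous of degree $\ell_N(b)$, and $n_{b(p_1)}=1$ by hypothesis. By \eqref{eq:R} and \eqref{eq:exp},
\[
\prod_kc_{z_k}(\ca R_k)=\prod_kc_{z_k}(\ca B_k)\prod_\delta\Big(1+\iota_*\frac{G_\delta}{n_{b(\delta)}(\psi)}\Big),\qquad
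G_\delta=\frac{n_{b(\delta)}(\psi)-n_{b(\delta)}(-\psi')}{\psi+\psi'}.
\]
Here $G_\delta$ is a polynomial in the $z_k,\psi,\psi'$ of degree $\ell_N(b(\delta))-1$. It is zero if $\ell_N(b(\delta))=0$.

Expand the product over $\delta$ as a sum over trees. Group the trees by the set $A$ of their edges adjacent to $v_0$. The stratum of the star graph $A$ is a product $X_0\times\prod_{\delta\in A}X_\delta$. Each $X_\delta$ is a space as in Section~\ref{sec:spaces}, with the node as its first marking and with vector $b(\delta)$ there. The class $\ca B_k$ is additive over the factors.

The remaining edges run over all trees for the $X_\delta$. Together with the denominator $n_{b(\delta)}(\psi)$, they turn $\ca B_k$ into $\ca R_k$ on $X_\delta$. We obtain
\begin{equation}\label{eq:star}
\prod_kc_{z_k}(\ca R_k)=\sum_A\xi_{A*}\Big[\prod_kc_{z_k}\big(\ca B_k^{X_0}\big)\prod_{\delta\in A}\Big(G_\delta\prod_kc_{z_k}\big(\ca R_k^{X_\delta}\big)\Big)\Big].
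\end{equation}

Multiply by $\mathsf s\,\Pi_N$. On the stratum of $A$, the classes $\mathsf s$, $\mathsf b_j$ and $\mathsf d_j$ are external products of the corresponding classes on the factors. The bundle $\ca P_{jk}$ is the direct sum of a bundle from $X_0$ and one summand for each $\delta\in A$. On $\DRL_j\cap\DRL_k$ that summand is the period bundle of $X_\delta$. So $\mathsf s\,\Pi_N$ restricts to the external product of a class on $X_0$ with the classes $\mathsf s\,\Pi_N$ of the $X_\delta$.

Now take constant terms, first in $z_1$, then in $z_2$, and so on. At each stage every term of \eqref{eq:star}, multiplied by $\mathsf s\,\Pi_N$, is a polynomial in the current variable. This follows from Proposition~\ref{prop:flags}(2) on the $X_\delta$ and from Lemma~\ref{lem:block} on $X_0$. So taking the constant term means setting that variable to zero in each factor.

The term $A=\emptyset$ becomes $\mathsf s\,\Pi_N\prod_ke(\ca B_k)$. Every other term becomes a sum of external products, each having a factor
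\[
\psi^i\,\mathsf s\,\Pi_N\prod_ke(\ca R_k)\quad\text{on some }X_\delta,\qquad i<\ell_N(b(\delta)).
\]
The map from the stratum to $S$ factors through forgetting the light points of $X_\delta$. So these terms push forward to zero by Lemma~\ref{lem:vanish}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vanish}]
By Proposition~\ref{prop:flags}, the class is $\psi_1^i\,\mathsf s\,\mathsf b_1\cdots\mathsf b_N\cap Z_N$. The jets of the horizontal sections of $E_N$ define a proper map $\ca F_N\to\mathbf{Gr}$ over $S$. Under it $V_x^\vee$ has Chern roots $c_1(x^*\ca M_j)$. So $\mathsf s$ and $\mathsf b=\mathsf b_1\cdots\mathsf b_N$ are pulled back from $\mathbf{Gr}$.

Over smooth curves this map forgets the flag in $V_N$. The only constraint on the flag is its position relative to the filtration by order at $p_1$. Hence the fibres are finite flat covers of a Schubert cell of dimension $\ell_N(b(p_1))$. The dimension of $\psi_1^i\cap Z_N$ therefore exceeds that of the image of $Z_N$, and its pushforward to $\mathbf{Gr}$ is zero. The projection formula finishes the proof.
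\end{proof}

\section{Integrating out the divisors}\label{sec:end}

We return to the data $\mathbf a$ of the introduction, with $\nu$ large. Put $w_1=(a^1_N,\dots,a^1_1)$, and choose the $m_k$ so that $\deg\ca M_j=d+\nu-w_{1,j}$. Then $b(p_1)$ is decreasing, it equals $w_1$ in $\Lambda$, and
\begin{equation}\label{eq:plucker}
m_N=N\nu+\sum_{i\ge2}\wt(a^i).
\end{equation}

\begin{lemma}\label{lem:compare}
The pushforward of $\mathsf b\cap[\overline G]$ to $S$ is $\frac1{m_1!\cdots m_N!}\,\phi_*(\mathsf s\,\mathsf b\cap Z_N)$.
\end{lemma}

\begin{proof}
A $g^r_{d+\nu}$ with vanishing exactly $a^1$ at $p_1$ has a unique flag with orders $w_1$ there. So $\ca F_N^\circ$ is the cover of the smooth stack of these series obtained by ordering the points of each $D_k$. This cover is finite and flat of degree $\prod m_k!$.

Localise $\mathsf s$ on the locus where the vanishing at $p_2,\dots,p_n$ is at least $a^2,\dots,a^n$. By Lemma~\ref{lem:dim}, near $\ca F_N^H$ this locus has the expected dimension and its boundary has smaller dimension. So there $\mathsf s\cap Z_N$ is the closure of the preimage of $[G]$. Cycles that miss $\ca F_N^H$ are killed by $\mathsf b$. Now push forward along $\ca F_N\to\mathbf{Gr}$.
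\end{proof}

\subsection{Hain's formula for a torus}
Let $k,x_i$ be integers with $\sum x_i=k(2g-2+n)$. For a boundary divisor $\delta$, let $x_\delta$ be the degree of $\omega_{\log}^k(-\sum x_ip_i)$ on the outer part. Put
\[
\vartheta=\tfrac12\Big(\sum x_i^2\psi_i-k^2\kappa_1-\sum x_\delta^2\,\delta\Big).
\]
By \cite{Hain,GZ,DM}, the pullback of the zero section along the Abel--Jacobi section of this line bundle is $\vartheta^g/g!$ in $A^g(\Mct_{g,n})$, and $\vartheta^{g+1}=0$. Also by \cite{DM}, the class of the kernel of an isogeny of abelian schemes is its degree times the class of the zero section.

Now let $w_i\in\Lambda$ satisfy $\sum w_i=(2g-2+n)\rho$. They define a section of the Jacobian tensored with $\Lambda$. Put
\[
\Theta=\tfrac12\Big(\sum|w_i|^2\psi_i-|\rho|^2\kappa_1-\sum|w_\delta|^2\,\delta\Big).
\]
Choose non-zero orthogonal vectors $\xi_1,\dots,\xi_r$ in the dual lattice of $\Lambda$. That lattice has discriminant $N$, so their span has index $I$ with $NI^2=\prod|\xi_i|^2$. Applying $\xi_i$ to the weights gives a class $\vartheta_i$, and $\Theta=\sum\vartheta_i/|\xi_i|^2$. Hence the pullback of the zero section is
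\begin{equation}\label{eq:hain}
I^{-2g}\prod_i\frac{\vartheta_i^g}{g!}=N^g\frac{\Theta^{gr}}{(gr)!}.
\end{equation}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\gamma=\prod_{j\ge2}\mathsf d_j\mathsf p_j$. Combine Lemma~\ref{lem:compare} with Propositions~\ref{prop:flags}, \ref{prop:star} and \ref{prop:diag}. They show that the pushforward of $\mathsf b\cap[\overline G]$ is
\begin{equation}\label{eq:sum}
\sum_{s\ge0}\frac{(-1)^s}{s!}\sum_\sigma\prod_i\sgn(\sigma_i)\cdot\phi_*\big(\mathsf c_1\cdots\mathsf c_s\,\gamma|_{X_\sigma}\big).
\end{equation}
The notation is as follows. Put $a^i=\rho$ for $n<i\le n+s$. The sum is over tuples $\sigma=(\sigma_2,\dots,\sigma_{n+s})$ of permutations, with $\sigma_i\ne1$ for $i>n$, such that $w_1$ and the $w_i=\sigma_ia^i$ add up to $(2g-2+n+s)\rho$ in $\Lambda$. The space $X_\sigma\subset X$ has $s$ light points $p_{n+1},\dots,p_{n+s}$, and on it
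\[
D_k=kH+\sum_{i\ge2}\Big(\sum_{j\le k}(w_{i,j}-\rho_j)\Big)p_i,\qquad
\mathsf c_l=c_1\Big(p_{n+l}^*\,\omega_\pi\big(\textstyle\sum_{i<n+l}p_i\big)\Big).
\]
The condition on $\sigma$ says exactly that these divisors have degrees $m_k$.

\textbf{Step 1: passing to $\Mct_{g,n+s}$.}
Let $\mathsf c'_l$ be the pullback of $\psi_{n+l}$ from $\Mct_{g,n+l}$, and let $\mathsf c'=\mathsf c'_1\cdots\mathsf c'_s$. The class $\psi_{n+l}$ vanishes on strata where $p_{n+l}$ lies on a trivalent rational vertex. So $\mathsf c'$ kills every stratum having a vertex that becomes unstable when the new points are forgotten.

Pull everything back to the preimage of $S$ in $\Mct_{g,n+s+\nu}$. This space is proper and birational over $X_\sigma$, and also over $S\times_{\Mct_{g,n}}\Mct_{g,n+s}$. On it, $\mathsf c_l-\mathsf c_l'$ is a combination of divisors with a rational tail. Each such tail contains at least two of $p_2,\dots,p_{n+l-1}$ and at most one of $p_1,\dots,p_n$. These divisors are killed by $\mathsf c'_1\cdots\mathsf c'_{l-1}$. By induction, $\mathsf c_1\cdots\mathsf c_s=\mathsf c'$.

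On $X_\sigma$ the bundles $\ca L_j$ do not involve $H$. Their Abel--Jacobi sections are the coordinates of the section attached to $w_1,\dots,w_{n+s}$. So $\prod\mathsf d_j$ is the pullback of \eqref{eq:hain}. The class $\mathsf Q$ of Lemma~\ref{lem:period} is the pullback of the class with the same formula on $\Mct_{g,n+s}$. Indeed, forgetting a point $q$ pulls $[f]_\delta$ back to the sum of the two classes $[f]$ above $\delta$, and pulls $f(\psi_1)$ back to $f(\psi_1)+[f]_{\{p_1=q\}}$.

Thus \eqref{eq:sum} is the pullback to $S$ of a class on $\Mct_{g,n}$. That class is $N^g$ times the coefficient of $t^g$, in codimension $g(N^2-1)$, of
\begin{equation}\label{eq:last}
\sum_{s\ge0}\frac{(-1)^s}{s!}\sum_\sigma\prod_i\sgn(\sigma_i)\cdot\epsilon_*\big(\mathsf c'\exp(\Theta+\mathsf Q)\big),
\end{equation}
where $\epsilon\colon\Mct_{g,n+s}\to\Mct_{g,n}$ is the forgetful map.

\textbf{Step 2: forgetting the new points.}
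By \eqref{eq:exp}, $\exp(\Theta+\mathsf Q)$ is a sum over trees with $n+s$ legs, with vertex, leg and edge factors as in \eqref{eq:formula}. Each tree carries the unique weights with $w(v)=-\chi_v\rho$ at all vertices. After multiplying by $\mathsf c'$, only the trees obtained by attaching the new legs to vertices of a stable tree $\Gamma$ with $n$ legs survive.

Each new leg has $|w_i|=|\rho|$. So its cotangent class occurs only through $\kappa_1-\sum_{\text{new}}\psi_i$. Modulo strata killed by $\mathsf c'$, this class and all the other cotangent classes are pulled back from the stratum of $\Gamma$. Suppose that the vertex $v$ of $\Gamma$ receives $s_v$ new legs. By the dilaton equation, its part of $\mathsf c'$ pushes forward to
\[
(-\chi_v)(1-\chi_v)\cdots(s_v-1-\chi_v)=(-1)^{s_v}s_v!\binom{\chi_v}{s_v}.
\]
In terms of the half-edges of $\Gamma$, the condition at $v$ reads $w(v)+\chi_v\rho+\sum_{\text{new}}(\sigma_i\rho-\rho)=0$. Summing over the new legs and their permutations, the vertex contributes
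\[
\CT\Big[y^{w(v)+\chi_v\rho}\sum_{s_v\ge0}\binom{\chi_v}{s_v}\Big(\sum_{\sigma\ne1}\sgn(\sigma)y^{\sigma\rho-\rho}\Big)^{s_v}\Big]=\CT\big[y^{w(v)}\Delta(y)^{\chi_v}\big].
\]
So \eqref{eq:last} equals \eqref{eq:formula}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
Localise $\mathsf b$ and $\mathsf s$ in Lemma~\ref{lem:compare}. At a point of the support, the spaces $V_N$ with the base points $H$ removed are the aspects of a limit $g^r_d$ with vanishing at least $\mathbf a$. So we obtain a cycle on the preimage of $\widetilde{\ca H}^r_g(\mathbf a)$ in $S$.

Over the smooth curves, the condition along $H$ cuts the pullback of $\ca G^r_g(\mathbf a)$ out of the Cohen--Macaulay stack $G$. Where this has the expected dimension we get its fundamental cycle \cite[Proposition 14.1]{Fulton}. Pull back to the alteration $S'$, push forward to $\Mct_{g,n}$, and divide by the degree.

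For $r=1$, consider a component of genus $g_v$ with $n_v$ markings and nodes. A pencil ramified only at these points is determined, up to finitely many choices, by their images in $\mathbb P^1$. So these pencils move in dimension at most $n_v-3$. Hence $\widetilde{\ca H}^1_g(\mathbf a)$ has codimension at least $3g$ in every stratum. By the smoothing theorem of \cite{EH1}, all its components are regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Fix $\Gamma$ and the $\sigma_i$, and expand each $\Delta(y)^{\chi_v}$ as a product of geometric series. Let $\alpha_1,\alpha_2,\dots$ list the exponents of the $y_j/y_k$ with $j<k$, each repeated $2g-2+n$ times. The sum over weightings becomes a sum over integers $x_c\ge0$ with
\[
\sum_cx_c\alpha_c=(2g-2+n)\rho-\sum_iw_i.
\]
The edge weights are affine-linear in $\mathbf a$ and the $x_c$. So the summand is a polynomial in them, of degree at most $2gr+gN(N-1)$.

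Write it in terms of products of binomial coefficients $\binom{x_c+k}{k}$. Inserting such a factor has the same effect as repeating $\alpha_c$ a further $k$ times. We are left with vector partition functions of lists of roots of type $A_r$. These lists are unimodular. So each function is piecewise polynomial, of degree at most the length of the list minus $r$ \cite{Sturmfels}. Adding the degrees gives the bound.
\end{proof}

\appendix
\section{A calculation with diagonals}\label{sec:diag}

Let $\mathsf A$ be the $\mathbb Q$-algebra generated by symbols $K_x$ and $\langle x,y\rangle=\langle y,x\rangle$. Here $x\ne y$ run over $p_2,\dots,p_n$, the $q_l$ and the light points. The relations are
\[
\langle x,y\rangle K_x=\langle x,y\rangle K_y=-\langle x,y\rangle^2,\qquad \langle x,y\rangle\langle y,z\rangle=\langle x,y\rangle\langle x,z\rangle,
\]
together with $\langle p_i,p_j\rangle=\langle p_i,q_l\rangle=0$. Send $K_x$ to the cotangent class at $x$ and $\langle x,y\rangle$ to the divisor $x=y$. This maps $\mathsf A$ to $A^*(X)$, and likewise to the Chow ring of any base carrying a curve with such sections in its smooth locus.

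Call a partition $P$ of the points \emph{admissible} if no block contains a point $p_i$ together with another $p_j$ or a $q_l$. For such $P$ define $\loc_P\colon\mathsf A\to\mathbb Q[K_B:B\in P]$ as follows. It sends $K_x$ to $K_B$ for $x\in B$. It sends $\langle x,y\rangle$ to $-K_B$ if $x,y$ lie in one block $B$, and to $0$ otherwise.

The algebra $\mathsf A$ is spanned by the products of a partial diagonal $\langle P\rangle$ with a monomial in the $K_B$, $B\in P$. Moreover $\loc_{P'}\langle P\rangle\ne0$ exactly when $P$ refines $P'$. By triangularity, \emph{an element of $\mathsf A$ is determined by its images under the $\loc_P$.}

The classes $\mathsf b_j$ and $\mathsf s$ lift to $\mathsf A$. So does $\operatorname{ch}\ca B_k$. Indeed, the inner bracket of \eqref{eq:B} equals
\[
\big(\omega^k(D_k)-\omega^k\big)+(\ca O-\omega)\otimes\sum_{j\le k}\big(\ca M_j^{-1}-\omega^{j-1}\big),
\]
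which is a signed sum of line bundles on the light sections.

Suppose that a set $B$ contains $\mu_k$ points of $D_k$, and put $\mu_0=0$. Its \emph{type} is the vector $\beta$ with $\beta_j=\mu_j-\mu_{j-1}+j-1$. We write $\mu(B)!=\prod_k\mu_k!$.

\begin{lemma}\label{lem:block}
The product $e(\ca B_1)\cdots e(\ca B_{k-1})\,c_z(\ca B_k)$ is a polynomial in $z$. The value $\loc_P\prod_{k<N}e(\ca B_k)$ is zero unless the type of each block has distinct non-negative entries. In that case it equals
\[
\prod_{B\in P}(-K_B)^{\mu_1+\dots+\mu_{N-1}}\,\frac{\Delta(\beta)\,\mu(B)!}{\beta_1!\cdots\beta_N!}.
\]
\end{lemma}

\begin{proof}
On a block put $u=e^{K_B}$. Then $\ca M_j$ has character $u^{-\beta_j}$, and the block contributes to $\loc_P\operatorname{ch}\ca B_k$ the term
\[
u^{-\beta_{k+1}}\Big(\frac{u^{k-\mu_k}-1}{1-u}+\sum_{j\le k}u^{\beta_j}\Big).
\]
Suppose that $\beta_1,\dots,\beta_k$ are distinct and non-negative, as is the case for $k=1$. Their sum is $\mu_k+\binom k2$, so they include every integer $c$ with $0\le c<k-\mu_k$. The term above is therefore $\sum_cu^{c-\beta_{k+1}}$. Here $c$ runs over the $\mu_k$ integers $c\ge k-\mu_k$ that are negative or among $\beta_1,\dots,\beta_k$.

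Its Chern polynomial is thus a polynomial in $z$. Since $\beta_{k+1}=\mu_{k+1}+k-\mu_k\ge k-\mu_k$, its constant term vanishes exactly when $\beta_{k+1}$ is negative or equal to an earlier $\beta_j$. Otherwise the constant term is
\[
(-K_B)^{\mu_k}\,\frac{\mu_{k+1}!}{\beta_{k+1}!}\prod_{j\le k}(\beta_{k+1}-\beta_j).
\]
Both claims follow by induction on $k$, using $\mu_1=\beta_1$.
\end{proof}

\begin{proposition}\label{prop:diag}
In the situation of Section~\ref{sec:end}, let $\gamma\in A^*(X)$ be invariant under permuting the points of each $D_k$. Then
\[
\frac1{m_1!\cdots m_N!}\,\phi_*\Big(\gamma\,\mathsf s\,\mathsf b\prod_{k<N}e(\ca B_k)\Big)
\]
is equal to \eqref{eq:sum}.
\end{proposition}

\begin{proof}
Put $\Phi=\mathsf s\,\mathsf b\prod_ke(\ca B_k)$, and suppose that $\loc_P\Phi\ne0$. A block containing $c$ of the $q_l$ contributes to $\loc_P\mathsf b$ the factor
\[
(-K_B)^{Nc}\prod_j\beta_j(\beta_j-1)\cdots(\beta_j-c+1).
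\]
So its entries $\beta_j$ are at least $c$, and $\mu_N\ge Nc$. The block containing $p_i$ contributes to $\loc_P\mathsf s$ the factor
\[
(-K_B)^{\wt(a^i)}\det\big(\beta_j(\beta_j-1)\cdots(\beta_j-a^i_l+1)\big)_{j,l}\big/\Delta(\beta).
\]
So some rearrangement of $\beta$ is at least $a^i$, and $\mu_N\ge\wt(a^i)$.

By \eqref{eq:plucker}, all these inequalities for $\mu_N$ are equalities. Hence the block of $p_i$ has type $\sigma_Ba^i$, and each other block has type $\sigma_B\rho+(c,\dots,c)$, for permutations $\sigma_B$. For such a partition, Lemma~\ref{lem:block} gives
\begin{equation}\label{eq:locPhi}
\loc_P\Phi=\prod_{B\in P}\sgn(\sigma_B)\,\mu(B)!\,(-K_B)^{\mu_1+\dots+\mu_N}.
\end{equation}

A \emph{pattern} is a partition of the light points into the following sets:
\begin{itemize}
\item a set of type $\rho+(1,\dots,1)$ attached to each $q_l$;
\item a possibly empty set of type $\sigma_ia^i$ attached to each $p_i$, for $2\le i\le n$;
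\item some number $s$ of \emph{free} sets, of types $\sigma_{n+l}\rho$ with $\sigma_{n+l}\ne1$.
\end{itemize}
Order the free sets in any way. Making the points of each set coincide, and equal to the point it is attached to if there is one, defines a partial diagonal. This diagonal is a copy of $X_\sigma$. On it $\mathsf c_l=K_{p_{n+l}}+\sum_{2\le i<n+l}\langle p_i,p_{n+l}\rangle$. We claim that
\begin{equation}\label{eq:pattern}
\Phi=\sum_{\text{patterns}}(-1)^s\prod_i\sgn(\sigma_i)\prod_{\text{sets }B}\mu(B)!\cdot\mathsf c_1\cdots\mathsf c_s\,[X_\sigma].
\end{equation}

Apply $\loc_P$. A pattern contributes zero unless each of its sets, with its point of attachment, lies within a block. It also contributes zero if a block contains two of $p_2,\dots,p_{n+s}$, because the factor $\mathsf c_l$ of the second one maps to $K_B-K_B$.

So in a contributing pattern, the block of $p_i$ contains only the set attached to $p_i$. Each other block consists of its points $q_l$, their sets, and at most one free set. Such patterns exist exactly for the partitions occurring in \eqref{eq:locPhi}. The number of ways to split a block $B$, multiplied by the factorials of its sets, is $\mu(B)!$. The signs and the powers of $K_B$ also agree with \eqref{eq:locPhi}. This proves \eqref{eq:pattern}.

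For given $\sigma$ there are $\prod_km_k!\big/\prod_B\mu(B)!$ patterns with ordered free sets, and each pattern has $s!$ orderings. Multiplying \eqref{eq:pattern} by $\gamma$ and pushing forward gives the result.
\end{proof}

\end{document}
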